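# The Lane–Emden system on both sides of the critical hyperbola

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every smooth bounded domain with nontrivial integral homology, the Lane–Emden system has a positive solution for all exponents in an open neighbourhood of the critical hyperbola. In particular, the Bahri–Coron theorem for $-\Delta u=u^p$ persists for slightly supercritical $p$, with no further assumption on the domain. We also describe the blow-up of arbitrary positive solutions as the exponents approach the hyperbola from below, assuming neither convexity nor an energy bound.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain. We consider classical solutions of
$$-\Delta u=v^p,\quad -\Delta v=u^q,\quad u,v>0\ \text{ in }\Omega,\qquad u=v=0\ \text{ on }\partial\Omega. \tag{LE}$$
A pair of positive exponents is *critical* if $\frac1{p+1}+\frac1{q+1}=\frac{n-2}n$. Below this hyperbola, (LE) is solvable whenever $pq\neq1$ [BMR]. On and above it, there is no solution if $\Omega$ is star-shaped [M].

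### Previous results

*Existence.* Bahri and Coron [BC] solved the scalar problem $-\Delta u=u^{(n+2)/(n-2)}$ when $\widetilde H_*(\Omega;\mathbb Z_2)\ne0$. Rabinowitz asked whether this extends to supercritical exponents (see [B]). Passaseo [P] gave counterexamples for $n\ge4$ and $p\ge\frac{n+1}{n-3}$. Slightly above the critical exponent, existence is known under additional hypotheses, such as symmetry, or a condition on the Green function that holds when $\Omega$ has a small hole [DFM]. For the critical system, the Bahri–Coron theorem is known in the biharmonic case $p=1$ [EO], and Jin and Kim [JK] treated domains with a small hole.

*Blow-up.* Guerra [G] analysed least energy solutions on convex domains. Choi [C] and Choi–Kim [CK] removed convexity for those solutions. Kim and Moon [KM] treated families of bounded energy on convex domains, for $n\geq4$ and $\max\{1,\frac3{n-2}\}<p<q$. They asked whether convexity and the restrictions on $n$ and $p$ can be removed.

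*Entire solutions.* Following OpenAI's proof of the Lane–Emden conjecture, Guo, Hu, Peng and Yuan [GHPY] recently classified all positive entire solutions for critical pairs.

### New results

**Theorem 1.** *Suppose $\widetilde H_*(\Omega;\mathbb Z)\neq0$. Then (LE) has a solution for every $(p,q)$ in an open neighbourhood of the whole critical hyperbola.*

If $p=q$, testing the difference of the equations with $u-v$ gives $u=v$. This yields a statement about the scalar equation.

**Corollary.** *If $\widetilde H_*(\Omega;\mathbb Z)\ne0$, there is $\delta>0$ such that $-\Delta u=u^p$ has a positive Dirichlet solution for all $1<p<\frac{n+2}{n-2}+\delta$.*

This answers Rabinowitz's question affirmatively near the critical exponent. The hypothesis is also weaker than that of [BC], since odd torsion is allowed. By the Hurewicz and Whitehead theorems, it covers every simply connected noncontractible domain.

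For the second theorem, let $p_j\le q_j$, let $(p_j,q_j)$ converge to a critical pair $(p,q)$, and put
$$\epsilon_j=\frac n{p_j+1}+\frac n{q_j+1}-(n-2),\qquad \alpha_j=\frac{2(p_j+1)}{p_jq_j-1},\qquad\beta_j=\frac{2(q_j+1)}{p_jq_j-1}.$$
Let $(U,V)$ be the positive radial entire solution for $(p,q)$ with $V(0)=1$. Its translates and rescalings are called *bubbles*.

**Theorem 2.** *Let $\Omega$ be any smooth bounded domain, let $\epsilon_j\ge0$, and let $(u_j,v_j)$ be any solutions of (LE) with exponents $(p_j,q_j)$. Then $u_j,v_j$ are uniformly bounded in a fixed neighbourhood of $\partial\Omega$, and $\sup_j\int v_j^{p_j+1}<\infty$.*

*If $\max v_j\to\infty$, then along a subsequence there are points $x_j^1,\dots,x_j^k$ with distinct limits $x^i\in\Omega$, and mutually comparable scales $\mu_j^i\to0$, such that*
$$\big((\mu^i_j)^{\alpha_j}u_j,\ (\mu^i_j)^{\beta_j}v_j\big)(x_j^i+\mu_j^i\,\cdot)\to(U,V)\quad\text{in }C^2_{\rm loc},$$
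$$v_j(x)\le C\sum_i\frac{(\mu_j^i)^{n-2-\beta_j}}{(\mu_j^i+|x-x_j^i|)^{n-2}},\qquad v_j^{p_j+1}\rightharpoonup\Big(\int V^{p+1}\Big)\sum_i\delta_{x^i}.$$

This removes the convexity, energy, dimension and exponent restrictions from the bubbling theorem of [KM].

The neighbourhood in Theorem 1 is not explicit, and noncontractible domains with trivial integral homology are not covered. The preprint [GHPY] is used only in Theorem 2, and only when the energy is not already known to be bounded.

**Method.** For Theorem 1 we deform the supercritical power into an asymptotically critical one. The deformation is so slow that solutions of bounded energy never reach the deformed range (§2). We then give a version of the Bahri–Coron barycentre argument that is stable under this deformation (§§3–5). Theorem 2 (§6) follows Schoen's scheme of isolated simple blow-up points, as in [Li, KM]. As in [C, CK], a local Pohozaev identity excludes boundary blow-up. We obtain the required sign by a reflection argument.

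### Notation and quoted results

For a critical pair set
$$s=p+1,\quad r=\frac{q+1}q,\quad\tau=\frac1r,\quad\theta=s\tau,\quad\alpha=\frac n{q+1},\quad\beta=\frac n{p+1},\quad\frac1\gamma=\tau-\frac1n .$$
Then $pq>1$, $\frac1s=\tau-\frac2n$, $\theta=1+\frac{2s}n$ and $\alpha+\beta=n-2$. The number $\tau\in(\frac2n,1)$ parametrizes the hyperbola. If $\gamma'$ is the conjugate of $\gamma$, then $W^{2,r}\subset W^{1,\gamma}\subset L^{p+1}$ and $W^{2,s/p}\subset W^{1,\gamma'}\subset L^{q+1}$.

Let $\Gamma$ be the fundamental solution of $-\Delta$, let $If=\Gamma*f$, and let $G$ be the Green operator of $\Omega$. Let $K=K_\tau$ be the norm of $I:L^r\to L^s$, the sharp Hardy–Littlewood–Sobolev (HLS) constant.

**(F1)** [H, HV] Every positive entire solution in $L^{q+1}\times L^{p+1}$ is a bubble. If $p\le q$, then $U^q\in L^1$ and $V\asymp(1+|x|)^{2-n}$.

**(F2)** [L, Lio, with (F1)] The probability density $\varphi=U^{q+1}/\int U^{q+1}$ satisfies $\|I\varphi^\tau\|_s=K$. Probability densities with $\|I\rho_j^\tau\|_s\to K$ converge to $\varphi$ in $L^1$ after translations and dilations.

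**(F3)** [S] A bounded sequence $v_j$ in $\dot W^{1,\gamma}(\mathbb R^n)$ has a subsequence with a profile decomposition. The profiles $V^i$ are weak limits of $(\mu^i_j)^\beta v_j(y_j^i+\mu_j^i\cdot)$ along asymptotically orthogonal rescalings, and $\sum\|V^i\|_s^s<\infty$. If only finitely many are nonzero, then $v_j$ minus the sum of the rescaled profiles tends to $0$ in $L^s$.

**(F4)** [GHPY, Theorem 1.1] For a critical pair, every positive classical entire solution is a bubble.

## 2. A slowly deformed nonlinearity

Constants in this section are uniform on compact sets of critical pairs. Write $e(B)=\int_B(u^{q+1}+v^{p+1})$.

**Lemma 2.1.** *Let $u,v\ge0$ satisfy $-\Delta u\le C_0v^p$ and $-\Delta v\le C_0u^q$ weakly in $\mathbb R^n$, with $e(\mathbb R^n)\le C_0$. There are $c_0,c,C>0$, depending on $C_0$, with the following properties.*

*(a) If $e(B_R(x))\le c_0$ for all $x$, then $u\le CR^{-\alpha}$ and $v\le CR^{-\beta}$. In particular, $u$ and $v$ are always bounded.*

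*(b) For all $x$ and $\delta\in(0,1)$ there is $R\in[\delta,\sqrt\delta]$ with $e(B_{4R}(x)\setminus B_{R/2}(x))\le C\delta^c$.*

*Proof.* (a) The function $(v-C_0I(u^q1_{B_R}))_+$ is subharmonic in $B_R$ and at most $v$. By HLS and the mean value inequality, for $h\le\frac12$,
$$\int_{B_{hR}}v^{p+1}\le C\Big(\int_{B_R}u^{q+1}\Big)^{\theta}+Ch^n\int_{B_R}v^{p+1}.\tag{2.1}$$
The same holds with the components exchanged and $\theta$ replaced by $p(q+1)/(p+1)$. Both exponents exceed $1$. So for a small fixed $h$ and small $c_0$, the bound $e(B_R)\le c_0$ implies $e(B_{hR})\le h^{n-1}e(B_R)$.

Scale to $R=1$ and iterate. This gives $\int_{B_\delta(x)}(u^q+v^p)\le C\delta^{n-1}$ for all $x$ and all $\delta\le1$. The potentials of $u^q$ and $v^p$ restricted to unit balls are therefore bounded, and the same decomposition bounds $u$ and $v$.

(b) A nonnegative subharmonic function in $L^s(\mathbb R^n)$ vanishes, so $v\le C_0Iu^q$. Likewise $u\le C_0Iv^p$. Let $A_i=B_{2^{i+1}}(x)\setminus B_{2^i}(x)$ for $i\in\mathbb Z$, and let $a=\min(\alpha,\beta)$. Using HLS for $|i-j|\le1$ and Hölder's inequality otherwise,
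$$\|I(f1_{A_j})\|_{L^s(A_i)}\le C2^{-a|i-j|}\|f\|_{L^r(A_j)}.$$
The same bound holds from $L^{s/p}$ to $L^{q+1}$. By Jensen's inequality, the numbers $e_i=e(A_i)$ satisfy
$$e_i\le C\sum_j2^{-a|i-j|}e_j^{1+b}\quad\text{for some }b>0.$$
The set $\mathcal B=\{j:e_j>c_1\}$ has at most $C_0/c_1$ elements. For $L>0$ put
$$S_L=\sup_i e_i\,2^{\frac a2\min(\operatorname{dist}(i,\mathcal B),L)}.$$
Separating $j\in\mathcal B$ from $j\notin\mathcal B$ gives $S_L\le C+Cc_1^bS_L$. Fix $c_1$ small and let $L\to\infty$. Then $e_i\le C2^{-\frac a2\operatorname{dist}(i,\mathcal B)}$. For small $\delta$, some $i$ with $2^i\in[\delta,\sqrt\delta]$ has $\operatorname{dist}(i,\mathcal B)\ge c\log(1/\delta)$. For other $\delta$ the claim is trivial. ∎

For $0\le\varepsilon\le1$, let $\eta(t)=\varepsilon$ when $t\le1$ and $\eta(t)=\min\{\varepsilon,(\log t)^{-2}\}$ when $t>1$. Define
$$g(u)=u^q\exp\Big(-\int_u^\infty\eta(t)\frac{dt}t\Big).$$
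Then $ug'/g=q+\eta$, and $g(u)/u^q$ increases to $1$. Moreover
$$g(u)=e^{-2\sqrt\varepsilon}u^{q+\varepsilon}\quad\text{for }u\le M_\varepsilon:=\exp(\varepsilon^{-1/2}),\qquad M_0:=\infty.$$

**Proposition 2.2.** *Given $C_0\ge1$, there is $\varepsilon_0>0$ such that the following holds for $0\le\varepsilon<\varepsilon_0$. If $(u,v)$ is a positive classical Dirichlet solution of*
$$-\Delta u=\lambda v^p,\qquad-\Delta v=g(u)\quad\text{in }\Omega,\tag{2.2}$$
*with $0<\lambda\le C_0$ and $e(\Omega)\le C_0$, then $u\le M_\varepsilon$. Hence constant multiples of $u$ and $v$ solve (LE) with exponents $(p,q+\varepsilon)$.*

*Proof.* The zero extensions of $u,v$ satisfy the hypotheses of Lemma 2.1. Put $F=\frac{\lambda v^{p+1}}{p+1}+\int_0^ug$. For a smooth vector field $Z$, integration by parts gives
$$\int_{\partial\Omega}(Z\cdot\nu)u_\nu v_\nu=\int_\Omega\Big[(F-\nabla u\cdot\nabla v)\operatorname{div}Z+\sum_{i,j}\partial_iZ_j(\partial_iu\,\partial_jv+\partial_ju\,\partial_iv)\Big].\tag{2.3}$$
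Fix $x_0$ and a small $\delta$, and take $R$ from Lemma 2.1(b). If $B_{2R}(x_0)$ contains a point $\xi\in\partial\Omega$, set $y=\xi-R\nu(\xi)$. Then $(x-y)\cdot\nu\ge R/2-CR^2\ge0$ on $\partial\Omega\cap B_{2R}(x_0)$. Otherwise set $y=x_0$.

Let $Z=\chi(x)(x-y)$, where $\chi$ is a standard cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$. Testing (2.2) with $\chi u$ and $\chi v$ shows that, up to terms containing $\nabla\chi$,
$$(n-2)\int\chi\nabla u\cdot\nabla v=\int\chi\,(\alpha ug(u)+\beta\lambda v^{p+1}).$$
The left side of (2.3) is nonnegative. Therefore
$$\int\chi\,\mathcal D(u)\le C\int_{B_{2R}\setminus B_R}\Big(u^{q+1}+v^{p+1}+|\nabla u||\nabla v|+\frac{u|\nabla v|+v|\nabla u|}R\Big),$$
where
$$\mathcal D(u)=\frac{ug(u)}{q+1}-\int_0^ug=\frac1{q+1}\int_0^u\eta g\ \ge0.$$
Local $W^{2,r}$ and $W^{2,s/p}$ estimates up to the boundary, applied at scale $R$, bound $\|\nabla v\|_\gamma$ and $\|\nabla u\|_{\gamma'}$ on this annulus by a positive power of $e(B_{4R}\setminus B_{R/2})$. Hölder's inequality now gives
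$$\int_{B_\delta(x_0)}\mathcal D(u)\le C\delta^c\quad\text{for all }x_0\text{ and all small }\delta.$$

Suppose $M=\max u>M_\varepsilon$. Then $\eta\ge(\log M)^{-2}$ on $[0,M]$. So $\mathcal D(u)\ge c(\log M)^{-2}u^{q+1}$ where $u\ge1$, and
$$\int_{B_\delta(x_0)}u^{q+1}\le C(\log M)^2\delta^c.$$
Take $\delta$ to be a small constant times $(\log M)^{-2/c}$. By (2.1), $e(B_{\delta^2}(x_0))\le c_0$ for all $x_0$. Lemma 2.1(a) gives $M\le C(\log M)^C$. Thus $M$ is bounded independently of $\varepsilon$, which contradicts $M>M_\varepsilon$ for small $\varepsilon$. ∎

## 3. An iteration on probability densities

Assume $q>1$, so that $1<r<2$. Let $X$ be the set of probability densities on $\Omega$, with the $L^1$ metric. Put $A(f)=r\int_0^fg^{-1}$ and $\psi=A^{-1}$. The properties of $g$ give
$$A(f)\ge f^r,\qquad \lim_{f\to\infty}\frac{A(f)}{f^r}=1,\qquad A\le fA'\le rA,\qquad A''\ge cf^{r-2}.$$
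Define the continuous functionals
$$\Phi(\rho)=\|G\psi(\rho)\|_s,\qquad E(\rho)=(K/\Phi(\rho))^{n/2}\ge1 .$$

In place of a gradient flow we use a nonlinear power iteration. For $\rho\in X$ set
$$f=\psi(\rho),\quad v=Gf,\quad w=Gv^p,\quad u=\lambda w,\quad\tilde f=g(u),\quad T\rho=A(\tilde f),$$
where $\lambda>0$ is chosen so that $\int T\rho=1$. The integral $\int A(g(\lambda w))$ is jointly continuous in $\lambda$ and $w\in L^{q+1}$, and increases strictly from $0$ to $\infty$ with $\lambda$. So $T:X\to X$ is well defined and continuous.

We have $\|f\|_r,\|\tilde f\|_r\le1$ and $A'(\tilde f)=r\lambda w$. Integrate
$$A(f)-A(\tilde f)-A'(\tilde f)(f-\tilde f)\ge c(f-\tilde f)^2(f+\tilde f)^{r-2}$$
and use $\int A(f)=\int A(\tilde f)$. Hölder's inequality and the convexity of $f\mapsto\|Gf\|_s^s$ give
$$c\|f-\tilde f\|_r^2\le\lambda\int w(\tilde f-f)\le\frac\lambda s\big(\Phi(T\rho)^s-\Phi(\rho)^s\big).\tag{3.1}$$
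In particular $E(T\rho)\le E(\rho)$.

Also $\frac1r\le\lambda\int w\tilde f\le1$ and $\Phi(\rho)^s=\int wf\le\int w\tilde f\le K^s$. Hence, for any integer $N$, on $\{E\le N+1\}$ we have
$$C_0^{-1}\le\lambda\le C_0,\qquad e(\Omega)\le C_0.$$
Here $C_0=C_0(N)$ is independent of $\varepsilon$ and locally uniform in $\tau$.

Give the probability measures on $\overline\Omega$ the Kantorovich distance. Identify the symmetric product $SP^k=\overline\Omega^k/\mathfrak S_k$ with the set of measures $\frac1k\sum_{i=1}^k\delta_{x_i}$, repetitions allowed. The next lemma plays the role of Struwe's compactness theorem [St].

**Lemma 3.1.** *Let $0\le\varepsilon<\varepsilon_0(C_0(N))$, and suppose (LE) has no solution for $(p,q+\varepsilon)$. If $E(\rho_j)$ and $E(T\rho_j)$ have a common limit $k<N+1$, then $k$ is a positive integer, $\|T\rho_j-\rho_j\|_1\to0$, and $\operatorname{dist}(\rho_j,SP^k)\to0$.*

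*Proof.* It suffices to argue along subsequences. We may assume $\lambda_j\to\lambda>0$. By (3.1),
$$-\Delta u_j=\lambda_jv_j^p,\qquad-\Delta v_j=f_j=g(u_j)+o(1)\quad\text{in }L^r.$$
The pairs $(u_j,v_j)$ are bounded in $W^{2,s/p}\times W^{2,r}$, so they converge weakly and almost everywhere to a solution of (2.2). It is bounded by Lemma 2.1(a), hence classical. By Proposition 2.2 and our hypothesis, it is zero.

Thus $u_j$ and $f_j$ tend to zero in measure. Since $g(u)\sim u^q$ and $A(f)\sim f^r$ at infinity, $f_j-u_j^q\to0$ in $L^r$. Likewise, each of $\rho_j$, $T\rho_j$ and $u_jf_j$ differs from $u_j^{q+1}$ by $o(1)$ in $L^1$.

Apply (F3) to the zero extensions of $v_j$, and consider a nonzero profile. Since $\Omega$ is bounded and $v_j\rightharpoonup0$, its scales tend to zero, and the rescaled domains converge to $\mathbb R^n$ or to a half-space. Rescale $u_j$ as well. The limit solves
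$$-\Delta\bar u=\lambda\bar v^p,\qquad-\Delta\bar v=\bar u^q$$
in the limit domain and vanishes outside it. It has finite energy, with $\nabla\bar u\in L^{\gamma'}$ and $\nabla\bar v\in L^\gamma$. By Lemma 2.1(a) it is bounded, hence classical and positive.

In a half-space, apply (2.3) with $Z$ equal to the constant unit normal times a cutoff at radius $R$. The right side is $O(1/R)$, which contradicts Hopf's lemma. So the limit domain is $\mathbb R^n$.

By (F1), $(\bar u,\bar v)$ is a bubble up to constant factors depending only on $\lambda$. Consequently $m=\int\bar u^{q+1}=\lambda\int\bar v^s$ is the same for all nonzero profiles, and $\|\bar v\|_s=Km^\tau$ by (F2). There are therefore finitely many of them, say $k'$, and
$$\lambda_jv_j^s\rightharpoonup m\sum_{i=1}^{k'}\delta_{x_i},\qquad x_i\in\overline\Omega.$$
For smooth $\zeta$, Rellich's theorem gives
$$\int\zeta(u_jf_j-\lambda_jv_j^s)=\int\nabla\zeta\cdot(u_j\nabla v_j-v_j\nabla u_j)\to0.$$
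Hence $\rho_j\rightharpoonup m\sum\delta_{x_i}$ and $k'm=1$. Finally $\Phi(\rho_j)^s\to k'K^sm^\theta=K^s(k')^{1-\theta}$, which says $k=k'$. ∎

## 4. Test densities

Write $\Phi_\tau(\rho)=\|G\rho^\tau\|_s$ and $E_\tau$ for the functionals with $\varepsilon=0$. For a convex combination $\rho=\sum t_i\rho_i$, Minkowski's inequality gives
$$(G\rho^\tau)^s\ge\Big(\sum t_i(G\rho_i^\tau)^r\Big)^\theta\ge\sum t_i^\theta(G\rho_i^\tau)^s.$$
Since $\Phi_\tau^s=K^sE_\tau^{1-\theta}$, integration and Hölder's inequality yield
$$E_\tau(\rho)^{1-\theta}\ge\sum t_i^\theta E_\tau(\rho_i)^{1-\theta},\qquad E_\tau(\rho)\le\sum E_\tau(\rho_i).\tag{4.1}$$

Fix a compact set $\Lambda\subset\Omega$. For $x\in\Lambda$ let $\varphi_{x,\mu}=\mu^{-n}\varphi((\cdot-x)/\mu)$, and let $\rho_{x,\mu}\in X$ be its normalized restriction to $\Omega$.

**Lemma 4.1.** *Let $p\le q$. Then $E_\tau(\rho_{x,\mu})\to1$ uniformly on $\Lambda$ as $\mu\to0$. Moreover, there is $N$ such that for all small $\mu$, every convex combination $\sum_{i=1}^Nt_i\rho_{x_i,\mu}$ with $x_i\in\Lambda$ has $E_\tau<N$.*

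*Proof.* Let $W=I\varphi^\tau$, a multiple of $V$. For $L\ge1$ put $Q(L)=L^{2-n}\int_{B_L}W^p$. By (F1), $Q(L)$ is comparable to
$$L^{2-n},\qquad L^{2-n}\log(2L),\qquad L^{2-(n-2)p}$$
when $p$ is greater than, equal to, or less than $\frac n{n-2}$, respectively. Since $(n-2)p>2$, in all cases $Q(L)\to0$ and
$$L^{2-(n-2)p}+\int(L+|x|)^{2-n}W^p\,dx\le CQ(L).\tag{4.2}$$

*Gain from interaction.* Let a subscript $z$ denote translation by $z$. We claim that for all $t\in[0,1]$ and $z\in\mathbb R^n$,
$$\|I(t\varphi+(1-t)\varphi_z)^\tau\|_s^s\ge2^{1-\theta}K^s+cQ(1+|z|).\tag{4.3}$$
The left side is at least $\int(tW^r+(1-t)W_z^r)^\theta$. This integral is continuous in $(t,z)$ and at least $(t^\theta+(1-t)^\theta)K^s$, strictly so for $0<t<1$. That proves (4.3) when $z$ is bounded or $t\notin[\frac14,\frac34]$.

Now let $L=|z|$ be large and $t\in[\frac14,\frac34]$. Keep only $t\varphi$ on $B_{L/2}(0)$ and only $(1-t)\varphi_z$ on $B_{L/2}(z)$. Since $\varphi^\tau$ is radial and integrable, Newton's theorem gives
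$$I(t\varphi+(1-t)\varphi_z)^\tau\ge Y-o(1)(L+|x|)^{2-n},\qquad Y=t^\tau W+(1-t)^\tau W_z.$$
By (4.2), the left side of (4.3) is at least $\int Y^s-o(Q(L))$. We have $(a+b)^s\ge a^s+b^s$, with an additional term $ca^{s-1}b$ when $b\le Ca$. On $B_{L/2}(0)$ we have $cL^{2-n}\le W_z\le W$. Hence $\int Y^s\ge2^{1-\theta}K^s+cQ(L)$, which proves (4.3).

*Loss from the boundary.* Let $\rho=t\varphi_{x,\mu}+(1-t)\varphi_{y,\mu}$ with $x,y\in\Lambda$. Outside $\Omega$ we have $I\rho^\tau\le C\mu^\alpha\operatorname{dist}(\cdot,\Lambda)^{2-n}$. The maximum principle gives $G\rho^\tau\ge I\rho^\tau-C\mu^\alpha$ in $\Omega$. Since $\alpha s=(n-2)p-2$,
$$\|I\rho^\tau\|_s^s-\|G\rho^\tau\|_s^s\le C\mu^{\alpha s}+C\mu^\alpha\int_\Omega(I\rho^\tau)^p\le CQ(1/\mu).$$
Normalizing the restriction of $\rho$ only increases $\Phi_\tau$. Every convex combination of $\rho_{x,\mu}$ and $\rho_{y,\mu}$ is such a normalized restriction.

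*Pairing.* Taking $t=1$ gives $E_\tau(\rho_{x,\mu})\le1+C_1Q(1/\mu)$. If $|x-y|\le\delta$ and $\mu\le\delta$, then $Q(1+|x-y|/\mu)\ge c\delta^{-c}Q(1/\mu)$. So for a small fixed $\delta$ the gain dominates the loss:
$$E_\tau(t\rho_{x,\mu}+(1-t)\rho_{y,\mu})\le2-Q(1/\mu)\quad\text{for }|x-y|\le\delta\text{ and small }\mu.$$
Partition $\Lambda$ into $N_0$ sets of diameter at most $\delta$. Any $N$ points split into pairs lying in a common set and at most $N_0$ single points. By (4.1), the energy of any convex combination is at most
$$N+\big(C_1N_0-\tfrac12(N-N_0)\big)Q(1/\mu).$$
Choose $N>(2C_1+1)N_0$. ∎

**Proposition 4.2.** *Fix a critical pair with $p_0\le q_0$ and parameter $\tau_0$. There are $N$ and $\mu_0$ such that the following holds for all $\tau$ near $\tau_0$ and all small $\varepsilon\ge0$. Build $\rho_{x,\mu}$ from a suitable translate and dilate of the extremal $\varphi$ for $\tau$. Then convex combinations $\rho=\sum_{i=1}^kt_i\rho_{x_i,\mu}$, with $x_i\in\Lambda$ and $k\le N$, satisfy:*

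1. *$E(\rho)<k+1$ for $0<\mu\le\mu_0$;*
2. *$E(\rho)<N$ for $\mu=\mu_0$;*
3. *$E(\rho)^{1-\theta}\ge\sum t_i^\theta-o(1)$ as $\mu\to0$ with $\tau,\varepsilon$ fixed, uniformly in $t_i,x_i$.*

*Proof.* For $(\tau,\varepsilon)=(\tau_0,0)$, Lemma 4.1, (4.1) and compactness give (1) and (2) with a positive margin. We show that the perturbation is uniformly small.

By duality,
$$\Phi_\tau(\rho)=\sup_{\rho'\in X}\iint G(x,y)\rho(x)^\tau\rho'(y)^{1+\frac2n-\tau}\,dx\,dy.$$
This is convex in $\tau$ and lies between $0$ and $K_\tau$. The same applies on $\mathbb R^n$, so $K_\tau$ is itself finite and convex. Thus these functionals are locally Lipschitz in $\tau$, uniformly in $\rho$.

It follows that the extremals for $\tau$ form a maximizing family for $\tau_0$ as $\tau\to\tau_0$. By (F2), after translation and dilation they converge in $L^1$ to the extremal for $\tau_0$. Hence $\rho_{x,\mu}$ changes little in $L^1$, uniformly in $x$ and $\mu\le\mu_0$. Also $|\Phi_\tau(\rho)-\Phi_\tau(\rho')|\le K\|\rho-\rho'\|_1^\tau$.

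Next,
$$0\le\Phi_\tau(\rho)-\Phi(\rho)\le K\Big(\int_\Omega(\rho-\psi(\rho)^r)\Big)^\tau.\tag{4.4}$$
Given $\delta>0$, for small $\varepsilon$ we have $g(u)\ge(1-\delta)u^q$ on $[\delta,\infty)$. This gives $A(f)\le(1+C\delta)f^r+C\delta$. So the integral in (4.4) is at most $C\delta$, uniformly in $\rho\in X$ and in $\tau$ near $\tau_0$. This proves (1) and (2).

Now fix $\tau,\varepsilon$ and let $\mu\to0$. The test densities tend to zero in measure, uniformly, and $y-\psi(y)^r=o(y)$ as $y\to\infty$. So the right side of (4.4) tends to zero. Moreover $E_\tau(\rho_{x,\mu})\to1$ uniformly, because the Green functions of expanding balls increase to $\Gamma$. Now (3) follows from (4.1). ∎

## 5. Proof of Theorem 1

### 5.1 A product formula

If $\widetilde H_*(\Omega;\mathbb Z_2)\neq0$, use $\mathbb Z_2$ coefficients. Otherwise the integral homology, which is finitely generated, has torsion of some odd prime order. With coefficients modulo that prime, the homology is nonzero in two consecutive positive degrees, and we choose the odd one.

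In either case we have a coefficient field, a degree $d\ge1$, a class $\omega\in H^d(\overline\Omega)$, and a simplicial $d$-cycle $z$ in $\Omega$ with $\langle\omega,z\rangle=1$. Either $d$ is odd or the characteristic is $2$. Let $\Lambda$ be the support of $z$.

Represent $\omega$ by a map into an Eilenberg–MacLane space that is a topological abelian group. Summing its values at $k$ points defines a class $\omega_k\in H^d(SP^k)$.

Let $J_k=\Lambda^{*k}/\mathfrak S_k$ be the symmetric join. Its elements are unordered formal sums $\sum_{i=1}^kt_i[x_i]$ with $t_i\ge0$ and $\sum t_i=1$. Terms of weight zero are dropped, but equal points are not merged. It is a polyhedron of dimension $d_k=k(d+1)-1$ containing $J_{k-1}$, with $J_0=\emptyset$. On $O_k=J_k\setminus J_{k-1}$ define
$$\pi_k\Big(\sum t_i[x_i]\Big)=\frac1k\sum\delta_{x_i}\in SP^k.$$

A transposition multiplies the join cycle $z^{*k}$ by $(-1)^{(d+1)^2}$, which equals $1$ in our field. The fixed set of a nontrivial permutation has codimension at least $d+1\ge2$. So after equivariant subdivision, $\mathfrak S_k$ acts freely on the simplices of dimensions $d_k$ and $d_k-1$. In these degrees, summing over orbits identifies chains of $J_k$ with invariant chains of $\Lambda^{*k}$, compatibly with the boundary map. Thus $z^{*k}$ determines a $d_k$-cycle $z_k$ on $J_k$.

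Let $\partial^*:H^*(J_{k-1})\to H^{*+1}(J_k,J_{k-1})=H_c^{*+1}(O_k)$ be the connecting map.

**Lemma 5.1.** *For $k\ge2$ and $\xi\in H^{d_{k-1}}(J_{k-1})$,*
$$\langle\pi_k^*\omega_k\smile\partial^*\xi,\ z_k\rangle=\pm\langle\xi,z_{k-1}\rangle,$$
*with a sign depending only on $k$ and $d$.*

*Proof.* The top cohomology of $J_{k-1}$ is spanned by classes coming from $H_c^{d_{k-1}}(\Delta)$, where $\Delta$ is a small open disc inside a top simplex. So assume $\xi$ is such a class.

The weights are bounded below on $\Delta$. For small $a$, the points
$$(1-t)\sigma+t[x],\qquad\sigma\in\Delta,\quad x\in\Lambda,\quad0\le t<a,$$
form an open subset of $J_k$. It is the product of $\Delta$ with the open cone on $\Lambda$, and it meets $J_{k-1}$ in $\Delta$. By naturality, $\partial^*\xi$ comes from $\pm\xi\times1\times[dt]$ in $H_c^*(\Delta\times\Lambda\times(0,a))$.

On this product, $\pi_k^*\omega_k=1\times\omega\times1$ because $\Delta$ is contractible, and $z_k=\pm z_{k-1}\times z\times(0,a)$. The formula follows from $\langle\omega,z\rangle=1$. ∎

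### 5.2 The contradiction

Fix a critical pair $(p_0,q_0)$. By symmetry assume $p_0\le q_0$. Take $N,\mu_0$ from Proposition 4.2. Subcritical pairs are covered by [BMR]. It therefore suffices to solve (LE) for $(p,q+\varepsilon)$, where $(p,q)$ is critical and close to $(p_0,q_0)$, and $\varepsilon\geq0$ is so small that Proposition 4.2 holds and $\varepsilon<\varepsilon_0(C_0(N))$. Fix such exponents and suppose there is no solution.

**A filtration.** The function $\ell(\rho)=\inf_jE(T^j\rho)$ is upper semicontinuous. By Lemma 3.1 it is a positive integer whenever it is below $N+1$. So the sets
$$X_k=\{\ell\le k\}=\{\ell<k+1\},\qquad0\le k\le N,$$
are open, and $X_0=\emptyset$. Put $Y_k=X_k\setminus X_{k-1}$.

The compact polyhedron $SP^k$ is a retract of its open $\delta$-neighbourhood $\mathcal U_k$ in the space of probability measures, for small $\delta$. Use the retraction to extend $\omega_k$ to $\mathcal U_k$. By Lemma 3.1 there is $a\in(0,1)$ such that
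$$k\le E(T\rho)\le E(\rho)<k+a\quad\Longrightarrow\quad\text{the segment }[\rho,T\rho]\text{ lies in }\mathcal U_k.\tag{5.1}$$

Let $\chi$ be continuous and nondecreasing, equal to $0$ on $(-\infty,k+\frac a2]$ and to $1$ on $[k+a,\infty)$. On $X_k$ the sum $\vartheta(\rho)=\sum_{j\ge0}\chi(E(T^j\rho))$ is locally finite, hence continuous. Let $h_k(\rho)$ be the value at time $\vartheta(\rho)$ of the piecewise linear path through $\rho,T\rho,T^2\rho,\dots$.

Then $h_k$ is continuous, and $h_k(\rho)=\rho$ when $E(\rho)\le k+\frac a2$. If $j=\lfloor\vartheta(\rho)\rfloor$, then $E(T^j\rho)<k+a$, since otherwise $\vartheta(\rho)\ge j+1$. By (5.1), $\mathcal V_k=h_k^{-1}(\mathcal U_k)$ is an open neighbourhood of $Y_k$ in $X_k$.

**Cohomology classes.** Excision gives $H^*(X_k,X_{k-1})=H^*(\mathcal V_k,\mathcal V_k\setminus Y_k)$. So we may define
$$\xi_1=h_1^*\omega_1,\qquad\xi_k=h_k^*\omega_k\smile\partial^*\xi_{k-1}\in H^{d_k}(X_k,X_{k-1}).$$
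Here $\xi_{k-1}$ is regarded as a class on $X_{k-1}$, and $\partial^*$ is the connecting map of $(X_k,X_{k-1})$.

Let $F_\mu(\sum t_i[x_i])=\sum t_i\rho_{x_i,\mu}$. By Proposition 4.2(1), these maps send $(J_k,J_{k-1})$ to $(X_k,X_{k-1})$ for $\mu\le\mu_0$. By homotopy invariance, the numbers
$$n_k=\langle F_\mu^*\xi_k,z_k\rangle$$
do not depend on $\mu$. At $\mu=\mu_0$, Proposition 4.2(2) gives $F_{\mu_0}(J_N)\subset X_{N-1}$. Hence $n_N=0$.

Now let $\mu$ be very small. Since $\sum t_i^\theta\ge k^{1-\theta}$, Proposition 4.2(3) gives $E\circ F_\mu\le k+\frac a2$ on $J_k$. So $h_kF_\mu=F_\mu$ there.

On the compact set $Z_k=J_k\cap F_\mu^{-1}(Y_k)\subset O_k$ we have $E\circ F_\mu\ge k$. Hence $\sum t_i^\theta\le k^{1-\theta}+o(1)$ there, and strict convexity forces every $t_i$ to be close to $1/k$. Thus $\operatorname{dist}(F_\mu\sigma,\pi_k\sigma)<\delta$ on a neighbourhood of $Z_k$. On that neighbourhood the straight line homotopy joins $F_\mu$ to $\pi_k$ within $\mathcal U_k$.

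Pull back to $H^*(J_k,J_k\setminus Z_k)$, use excision, and then map to $H^*(J_k,J_{k-1})$. We obtain
$$F_\mu^*\xi_1=\omega|_\Lambda,\qquad F_\mu^*\xi_k=\pi_k^*\omega_k\smile\partial^*F_\mu^*\xi_{k-1}.$$
So $n_1=1$, and $n_k=\pm n_{k-1}$ by Lemma 5.1. This contradicts $n_N=0$ and proves Theorem 1. ∎

## 6. Proof of Theorem 2

This section is independent of §§2–5. We pass to subsequences freely. *Rescaling by $\ell$ about $y$* means replacing $(u_j,v_j)$ by $(\ell^{\alpha_j}u_j,\ell^{\beta_j}v_j)(y+\ell\,\cdot)$.

### 6.1 Harnack estimates and reflection

We use the comparison of components from [So]. Let $\sigma=\frac{p_j+1}{q_j+1}\le1$. A direct computation shows that $u_j-\sigma^{-1/(q_j+1)}v_j^\sigma$ is subharmonic where it is positive. It vanishes on $\partial\Omega$, so it is nonpositive. This gives the scale-invariant bounds
$$u_j^{q_j+1}\le Cv_j^{p_j+1},\qquad0\le-\Delta v_j\le Cv_j^{1+2/\beta_j}.\tag{6.1}$$

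**(H)** *Suppose $u,v>0$ solve $-\Delta v=c(x)v$ and $-\Delta u=\kappa v^p$ in a connected domain, with $0\le c\le C$ and a constant $\kappa\ge0$. Fix an interior point $P$. Then $u/u(P)$ and $v/v(P)$ are locally bounded in $C^{1,1/2}$, up to any smooth boundary portion where both vanish. They are locally bounded below in the interior, and $\kappa v(P)^p\le Cu(P)$.*

For $v$, this is the interior and boundary Harnack inequality together with elliptic regularity. On a smooth subdomain, $u$ is the Green potential of $\kappa v^p$ plus a nonnegative harmonic function. Both terms are at most $u(P)$ at $P$, and the first is comparable to $\kappa v(P)^p$ there. The claims for $u$ follow. By (6.1), (H) applies wherever $v_j$ is bounded.

Write $\Sigma_\lambda=\{0<x_n<\lambda\}$ and $z_\lambda(x)=z(x',2\lambda-x_n)$.

**Lemma 6.1.** *Let $u,v$ be positive superharmonic functions on $\{x_n>0\}$, continuous off a discrete subset of $\{x_n\ge1\}$. Suppose $-\Delta u\ge\kappa v^p$ and $-\Delta v\ge\kappa'u^q$ with constants $\kappa,\kappa'\ge0$. Suppose equality holds in $\Sigma_1$, with zero boundary values on $x_n=0$, and that $\kappa'u^q/v$ is bounded on $\Sigma_\lambda$ for each $\lambda<1$. Then $u_1-u$ and $v_1-v$ are positive and superharmonic in $\Sigma_1$.*

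*Proof.* Let $z$ denote either component, and put $z_*=z(x',\frac12)$. All constants below are independent of $x'$. By (H), for each $\lambda<1$ the $C^{1,1/2}$ norm of $z$ on $\{|y'-x'|\le1,\ 0\le y_n\le\lambda\}$ is at most $C_\lambda z_*$. By (H) and comparison with the Green function of the half-space,
$$z(y)\ge cz_*y_n\quad\text{for }|y'-x'|\le1,\ y_n\le3.$$

Call $\lambda$ *good* if $z_\lambda\ge z$ in $\Sigma_\lambda$ for both components. The two bounds give $\partial_nz>0$ in a thin strip, so all small $\lambda$ are good. Limits of good values are good.

If $\lambda\le1$ is good, then $z_\lambda-z$ is nonnegative and superharmonic in $\Sigma_\lambda$. It is at least $cz_*$ near $(x',0)$. Comparison with the Green function of the strip gives
$$z_\lambda(x)-z(x)\ge c_\lambda z_*(\lambda-x_n).\tag{6.2}$$
It remains to show that if $\lambda<1$ is good, so is $\lambda+\delta$ for all small $\delta$. Let $x\in\Sigma_{\lambda+\delta}$.

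- If $x_n\le2\delta$, then $z(x)\le C\delta z_*\le z_{\lambda+\delta}(x)$.
- If $2\delta<x_n\le\lambda-\sqrt\delta$, then (6.2) gives $z_{\lambda+\delta}(x)=z_\lambda(x-2\delta e_n)\ge z(x)-C\delta z_*+c\sqrt\delta z_*\ge z(x)$.
- If $x_n>\lambda-\sqrt\delta$, note that (6.2) gives $\partial_nz\ge cz_*$ on $x_n=\lambda$. Hence $\partial_nz>0$ for $|x_n-\lambda|\le3\sqrt\delta$, and again $z_{\lambda+\delta}(x)\ge z(x)$.

So $\lambda=1$ is good, and (6.2) gives positivity. ∎

Consequently, *there is no bounded positive Dirichlet solution of the critical system in a half-space that satisfies (6.1).* Indeed, by scaling and Lemma 6.1 it would be increasing in $x_n$. Its limit as $x_n\to\infty$ would be a positive entire solution independent of $x_n$, contrary to (F4).

### 6.2 Isolated blow-up points

Consider solutions that satisfy (6.1) in a fixed ball about $0$, with
$$\nabla v_j(0)=0,\qquad v_j\le C|x|^{-\beta_j}.$$
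By (H) at scale $R$, the values of $v_j$ on each small sphere $\partial B_R$ are comparable. Superharmonicity then gives $v_j\le Cv_j(0)$ on a smaller fixed ball.

Call $0$ an *isolated blow-up point* if also $v_j(0)\to\infty$. In that case put
$$\mu_j=v_j(0)^{-1/\beta_j},\qquad m_j=\mu_j^{n-2-\beta_j}\to0.$$
By (F4), the rescalings by $\mu_j$ converge to $(U,V)$, since the centre is the only critical point of $V$. Call the point *simple* if $v_j\le Cm_j(\mu_j+|x|)^{2-n}$ on a fixed ball.

**The limit at a simple point.** Fix $P\ne0$ and put $a_j=u_j(P)$, $b_j=v_j(P)$. By (H), $(u_j/a_j,v_j/b_j)\to(\hat u,\hat v)$ in $C^1_{\rm loc}$ away from $0$, and $b_j^{p_j}/a_j\to\kappa\in[0,\infty)$. These functions are positive and superharmonic, so they also converge in $L^1$ near $0$.

Since $(n-2)(1+2/\beta)>n$, (6.1) and dominated convergence give $u_j^{q_j}/m_j\rightharpoonup B_0\delta_0$, where $B_0=\int U^q$. Hence $b_j\asymp m_j$, and near $0$
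$$-\Delta\hat v=B\delta_0,\qquad-\Delta\hat u=\kappa\hat v^p+A\delta_0,\qquad B=B_0\lim\frac{m_j}{b_j}>0,\quad A\ge0.$$
If $p\ge\frac n{n-2}$, then $\kappa=0$, since $\kappa\hat v^p$ is locally integrable. If $p<\frac n{n-2}$, then $A=0$, since $v_j^{p_j}/a_j\le C|x|^{-(n-2)p_j}$.

Write
$$\hat v=B\Gamma+h,\qquad\hat u=A\Gamma+\kappa I\big((B\Gamma)^p\big)+w,$$
omitting the middle term if $\kappa=0$. Near $0$, $h$ is harmonic. If $\kappa=0$, so is $w$, and we set $\tilde w=w$.

If $\kappa>0$, put $\sigma_0=(n-2)(p-1)<2$. Then $\Delta w=O(|x|^{-\sigma_0})$, so $w$ is continuous and $|x||\nabla w|\to0$. Let $v_0=B\Gamma+h(0)$, and let $u_0$ be the potential of $\kappa v_0^p$ restricted to a small ball about $0$. Then $\tilde w=\hat u-u_0$ satisfies $\Delta\tilde w=O(|x|^{1-\sigma_0})$, so $\tilde w\in C^1$. In both cases, $\hat u$ is a radial function plus the $C^1$ function $\tilde w$.

**Lemma 6.2.** *At a simple point, for small $R$,*
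$$\alpha Bw(0)+\beta Ah(0)=-\lim_j\frac{\epsilon_j}{a_jb_j}\int_{B_R}v_j^{p_j+1}\le0,\tag{6.3}$$
$$B\nabla\tilde w(0)+A\nabla h(0)=0.\tag{6.4}$$
*If $\hat u,\hat v$ are positive and superharmonic on all of $\mathbb R^n$, with $-\Delta\hat u\ge\kappa\hat v^p$, then $\hat v=B\Gamma$.*

*Proof.* Omit the index $j$, and put $F=\frac{v^{p+1}}{p+1}+\frac{u^{q+1}}{q+1}$. The Pohozaev identities for dilations and translations are
$$\epsilon\int_{B_R}v^{p+1}=\int_{\partial B_R}\Big[R(2u_\nu v_\nu-\nabla u\cdot\nabla v+F)+\tfrac n{q+1}uv_\nu+\big(n-2-\tfrac n{q+1}\big)vu_\nu\Big],$$
$$0=\int_{\partial B_R}\big[u_\nu\nabla v+v_\nu\nabla u+(F-\nabla u\cdot\nabla v)\nu\big].$$
Divide by $a_jb_j$ and let $j\to\infty$. By (6.1), $F/(a_jb_j)\to\kappa\hat v^{p+1}/(p+1)$ on the sphere. The limit of the first identity is independent of $R$, because $\epsilon_j\to0$. We now let $R\to0$.

Suppose $\kappa=0$. The terms quadratic in $\Gamma$ cancel. The cross terms tend to $-\alpha Bw(0)-\beta Ah(0)$ in the first identity and to $-B\nabla w(0)-A\nabla h(0)$ in the second.

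Suppose $\kappa>0$, so $A=0$. In the first identity, the homogeneous pair $(\kappa I((B\Gamma)^p),B\Gamma)$ contributes $cR^{2-(n-2)p}$. The terms pairing $w$ with $B\Gamma$ tend to $-\alpha Bw(0)$. All other terms are $O(R^{n-(n-2)p})+o(1)$. The total is constant in $R$, so $c=0$ and (6.3) follows.

In the second identity, the radial pair $(u_0,v_0)$ contributes zero. The terms pairing $\tilde w$ with $v_0$ tend to $-B\nabla\tilde w(0)$. The rest are again $O(R^{n-(n-2)p})+o(1)$. This gives (6.4).

For the last claim, the Riesz representation shows that $h$ is nonnegative and superharmonic, and that $w\ge\kappa I(\hat v^p-(B\Gamma)^p)\ge0$. Suppose $h\not\equiv0$, so $h>0$. If $A>0$, this contradicts (6.3). If $A=0$, then $w(0)>0$: this follows from the last inequality when $\kappa>0$, and from $w=\hat u$ when $\kappa=0$. Again (6.3) fails. ∎

**Lemma 6.3.** *Isolated blow-up points are simple.*

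*Proof.* Let $\ell_j$ be the first radius at which the spherical mean of $v_j$ equals $2B_0m_j\Gamma$, capped at a small fixed radius. By Newton's theorem $V\le B_0\Gamma$, so $\ell_j/\mu_j\to\infty$. The simple bound holds in $B_{\ell_j}$ by the Harnack inequality on spheres.

If $\ell_j\to0$, rescale by $\ell_j$. The origin becomes a simple point, and $(\hat u,\hat v)$ is defined on $\mathbb R^n$. The mean of $\hat v$ on the unit sphere is twice that of $B\Gamma$, contradicting Lemma 6.2. So $\ell_j$ is bounded below. ∎

### 6.3 The global argument

**Step 1: selection of points.** Put $M_j=v_j^{1/\beta_j}$. By Hopf's lemma, the critical set of $v_j$ is compact in $\Omega$. Start with a global maximum of $v_j$. Then repeatedly add a critical point $y$ with the largest value of $M_j$ among those at distance at least $1/M_j(y)$ from the points already chosen. The process stops at a finite set $S_j$, and
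$$|x-y|M_j(x)\ge1\quad\text{for distinct }x,y\in S_j.\tag{6.5}$$
Every critical point $y$ satisfies $\operatorname{dist}(y,S_j)M_j(y)<1$. We claim that
$$\operatorname{dist}(y,S_j)M_j(y)\le C\quad\text{for all }y\in\Omega.\tag{6.6}$$

Otherwise, let $y_j$ maximize the left side, and rescale by $1/M_j(y_j)$ about $y_j$. By (6.1), the limit is a bounded positive solution in a half-space or in $\mathbb R^n$. The half-space was excluded in §6.1, so the limit is a bubble. Its strict maximum produces critical points $y_j'$ of $v_j$ with $\operatorname{dist}(y_j',S_j)M_j(y_j')\to\infty$, a contradiction.

**Step 2: a dichotomy.** Suppose that, possibly after rescaling, the domains converge, and the points of $S_j$ stay locally separated from each other and from the boundary. Let $S_\infty$ be their limit set. Then one of the following holds:

- (i) $v_j$ is locally bounded;
- (ii) every point of $S_\infty$ is a simple blow-up point, and $v_j\to0$ locally uniformly elsewhere.

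Indeed, by (6.6) and §6.2, each point of $S_\infty$ either is simple or has a neighbourhood on which $v_j$ is bounded. If some point is simple, (H) forces $v_j\to0$ off the simple points. Then (6.5) excludes points of the second kind.

**Step 3: separation.** Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. We claim that $|x-y|\ge c\,d(x)$ for distinct $x,y\in S_j$.

Otherwise choose $x_j,y_j$ minimizing $|x-y|/d(x)$, with the minimum tending to zero. Rescale by $|x_j-y_j|$ about $x_j$. The domains exhaust $\mathbb R^n$. By minimality, Step 2 applies, and $S_\infty$ contains $0$ and a unit vector.

In case (i), the limit is nonzero by (6.5). It is a bubble whose second component has two critical points, which is impossible. In case (ii), $\hat v$ has two poles, contradicting Lemma 6.2.

**Step 4: the boundary.** Let $x_j$ minimize $d$ on $S_j$, and suppose $d(x_j)\to0$. Rescale by $d(x_j)$ and apply a rigid motion, so that $x_j$ becomes $e_n$ and the domains converge to $\{x_n>0\}$. By Step 3 the dichotomy applies, and $S_\infty\subset\{x_n\ge1\}$.

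Normalize both components at $P=e_n/2$. In either case (H) gives a limit $(\hat u,\hat v)$. It satisfies the hypotheses of Lemma 6.1 with $\kappa'=\lim a_j^{q_j}/b_j$, because (6.1) and (6.6) give
$$\kappa'\hat u^q/\hat v\le C(1-x_n)^{-2}\quad\text{in }\Sigma_1.$$

In case (i), $\nabla\hat v(e_n)=0$. But Hopf's lemma for $\hat v_1-\hat v$ gives $\partial_n\hat v(e_n)>0$.

In case (ii), use the decomposition of §6.2 centred at $e_n$. The radial parts cancel under reflection in $x_n=1$, so near $e_n$
$$\hat v_1-\hat v=h_1-h,\qquad\hat u_1-\hat u=\tilde w_1-\tilde w.$$
Hopf's lemma gives $\partial_nh(e_n)>0$ and $\partial_n\tilde w(e_n)>0$. This contradicts (6.4).

**Step 5: conclusion.** The points of $S_j$ are uniformly separated from each other and from $\partial\Omega$, so their number is bounded. The boundary estimate follows from (6.6) and (6.1).

If $\max v_j\to\infty$, case (ii) holds in $\Omega$ itself. For a fixed $P\notin S_\infty$ we have $b_j\asymp(\mu_j^i)^{n-2-\beta_j}$ for every $i$, so the scales are comparable. The pointwise bound follows from simplicity and (H).

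By dominated convergence,
$$\int_{B_R(x_j^i)}v_j^{p_j+1}=(\mu_j^i)^{n-\beta_j(p_j+1)}\Big(\int V^{p+1}+o(1)\Big),\qquad\beta_j(p_j+1)-n=\tfrac12\beta_j(p_j+1)\epsilon_j.$$
This integral is bounded below, so (6.3) gives $\epsilon_j\le Ca_jb_j\le C(\mu_j^i)^c$. Hence $(\mu_j^i)^{\epsilon_j}\to1$, which proves the convergence of the energy measures. Since every subsequence has a further subsequence with these properties, the uniform bounds hold for the whole sequence. ∎

**Remarks.**

1. The proof identifies the outer profiles. We have $\hat v=\sum B_iG(\cdot,x^i)$. Also $\hat u=\sum A_iG(\cdot,x^i)$ if $p\ge\frac n{n-2}$, and $\hat u=\kappa G\hat v^p$ otherwise. Identities (6.3) and (6.4) at each $x^i$ are the laws for the blow-up rates and locations.
2. If the energy is assumed bounded, every limit to which we applied (F4) has finite energy, because $\beta_j(p_j+1)\ge n$. In that case (F1) replaces (F4).
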